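\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sG}{\mathscr G}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Complemented subspaces of sums of mixed-norm spaces]{Complemented subspaces of\\ $c_0(\ell_1)\oplus\ell_1(c_0)\oplus c_0(\ell_2)\oplus\ell_1(\ell_2)$}
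\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complemented subspaces of $c_0(\ell_1)\oplus\ell_1(c_0)\oplus c_0(\ell_2)\oplus\ell_1(\ell_2)$ up to isomorphism. Over the real field there are exactly $138$ infinite-dimensional ones, and all have an unconditional basis. Over the complex field each of these types becomes a family indexed by the integer cycles of a graph with at most four edges, and only the member indexed by zero has an unconditional basis. This also determines all complex structures on the $138$ real spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and organisation}

A subspace of a Banach space is called \emph{complemented} if it is the range of a bounded projection. Two basic problems about a space with an unconditional basis are to list its complemented subspaces up to isomorphism, and to decide whether each of them again has an unconditional basis; for the latter, see \cite[Section 1.d]{LT}.

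Complete answers are available for few spaces. Pe{\l}czy\'nski obtained them for $c_0$ and $\ell_p$ \cite{Pel}, and Odell for $\ell_p(\ell_2)$, $1<p<\infty$ \cite{Odell}. Edelstein and Wojtaszczyk treated finite direct sums of $c_0$ and the spaces $\ell_p$, by showing that every complemented subspace splits, up to isomorphism, into complemented subspaces of the summands \cite{EW}. Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT} then proved that each of
\[
 Z_1=c_0(\ell_1),\qquad Z_2=\ell_1(c_0),\qquad Z_3=c_0(\ell_2),\qquad Z_4=\ell_1(\ell_2)
\]
has a unique unconditional basis up to permutation. They also analysed the complemented subspaces of these spaces, and of their counterparts with finite-dimensional blocks,
\[
 F_1=\Bigl(\bigoplus_n\ell_1^n\Bigr)_{c_0},\quad
 F_2=\Bigl(\bigoplus_n\ell_\infty^n\Bigr)_{\ell_1},\quad
 F_3=\Bigl(\bigoplus_n\ell_2^n\Bigr)_{c_0},\quad
 F_4=\Bigl(\bigoplus_n\ell_2^n\Bigr)_{\ell_1}.
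\]

Albiac and Ansorena extended the uniqueness of the unconditional basis to direct sums of the $Z_i$ \cite{AA}. To our knowledge, both problems about complemented subspaces have remained open for these sums, already for $Z_1\oplus Z_2$. The splitting theorem of \cite{EW} depends on strict singularity of the operators between the summands, whereas any two of the $Z_i$ share an infinite-dimensional complemented subspace. We solve both problems for
\[
 W=Z_1\oplus Z_2\oplus Z_3\oplus Z_4,
\]
and hence for all its partial sums. The answer depends on the scalar field.

Write $Z_i=U_i(V_i)$, so that $U_i$ is the outer and $V_i$ the inner sequence space. We call the eleven spaces $c_0,\ell_1,\ell_2,F_1,\dots,F_4,Z_1,\dots,Z_4$ \emph{elementary}. A non-empty set $D$ of elementary spaces is \emph{hereditary} if
\[
 F_i\in D\implies U_i\in D\qquad\text{and}\qquad Z_i\in D\implies F_i,V_i\in D.
\]
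Let $W_D$ be the direct sum of the members of $D$. Over the reals, these are the only examples.

\begin{theorem}\label{th:real}
Let the scalars be real. Every infinite-dimensional complemented subspace of $W$ is isomorphic to $W_D$ for exactly one hereditary set $D$. There are exactly $138$ isomorphism classes of such subspaces, and each has an unconditional basis.
\end{theorem}

Over the complex field a second invariant appears. Let $\Gamma_D$ be the graph with vertex set $D\cap\{c_0,\ell_1,\ell_2\}$ which has one edge from $U_i$ to $V_i$ for each $Z_i\in D$. Its group of integer cycles, $H_1(\Gamma_D)$, is isomorphic to $0$, $\Z$ or $\Z^2$.

\begin{theorem}\label{th:complex}
Let the scalars be complex. There are complemented subspaces $W_{D,z}$ of $W$, indexed by the hereditary sets $D$ and the cycles $z\in H_1(\Gamma_D)$, such that every infinite-dimensional complemented subspace of $W$ is isomorphic to exactly one of them. Each of $W_{D,z}$ and $W_D$ is isomorphic to a complemented subspace of the other, and
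\[
 W_{D,0}\simeq W_D,\qquad W_{D,z}\oplus W_{D,z'}\simeq W_{D,z+z'},\qquad \overline{W_{D,z}}\simeq W_{D,-z},
\]
where the bar denotes the complex conjugate space.
\end{theorem}

The cycle $z$ is precisely the obstruction to splitting, and comparing the two theorems counts complex structures.

\begin{corollary}\label{cor:main}
Let $D$ be a hereditary set.
\begin{enumerate}[label=(\alph*)]
\item For $E=W_{D,z}$, each of the following is equivalent to $z=0$: $E$ has an unconditional basis; $E$ is isomorphic to a complex Banach lattice; $E\simeq E\oplus E$; $E\simeq E_1\oplus\dots\oplus E_4$ with $E_i$ complemented in $Z_i$.
\item Up to isomorphism, the complex spaces whose underlying real space is isomorphic to the real space $W_D$ are exactly the $W_{D,z}$, $z\in H_1(\Gamma_D)$.
\end{enumerate}
\end{corollary}

For example, the real space $c_0(\ell_1)\oplus\ell_1(c_0)$ has thirteen infinite-dimensional complemented subspaces up to isomorphism, and its complex structures are indexed by $\Z$. The complex space has those thirteen and one more for each non-zero integer. None of the additional ones has an unconditional basis, and each forms a counterexample to the Schroeder--Bernstein property with the whole space. For comparison, specially constructed spaces were used to disprove that property \cite{Gowers,GM}, to obtain more than one \cite{Bou86} or exactly countably many \cite{Cuellar} complex structures, and to find a non-separable complemented subspace of a Banach lattice which is not isomorphic to a lattice \cite{HMST}. We claim no novelty for the classification within a single $Z_i$, for which see \cite{BCLT}.

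The proof has two steps. First we show that each infinite-dimensional complemented subspace is mutually complemented with a unique $W_D$. This rests on a factorisation dichotomy for operators on $Z_i$. In proving it, we remove off-diagonal blocks by averaging signs over inner coordinates, a technique used by Acuaviva in \cite[Section 4]{Acu1} and \cite{Acu2}. The spaces mutually complemented with $W_D$ are parametrised by the $K_0$-group of its algebra of operators, and the second step computes this group.

The use of $K$-theory in isomorphism problems goes back to Gowers and Maurey \cite{GM}, and the index which occurs for sums such as $c_0\oplus\ell_2$ is due to Douady \cite{Douady}; see also Laustsen \cite{Lau}. Our computation follows the pattern of the coarse Mayer--Vietoris argument of Higson, Roe and Yu \cite{HRY}. It shifts the degree twice, which is why real and complex Bott periodicity give different results.

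\subsubsection*{Organisation.}
Section~\ref{sec:notation} fixes notation and states the results that we quote. Section~\ref{sec:operators} deals with operators on and between the summands of $W$. The two steps above occupy Sections~\ref{sec:support} and~\ref{sec:K}, and they are combined in Section~\ref{sec:main}.

\section{Notation and preliminary results}\label{sec:notation}

\subsection{Basic notation}
The scalar field $\K$ is $\R$ or $\CC$, operators are bounded and linear, and $\sB(X)$ is the algebra of operators on $X$. We write $E\prec X$ if $E$ is isomorphic to a complemented subspace of $X$, and $E\sim X$ if $E\prec X\prec E$. An operator \emph{factors through} an operator $T$ if it has the form $ATB$, and through a space $Y$ if it factors through $I_Y$. If $E$ is a complex space, then the complexification of its underlying real space $E_\R$ is isomorphic to $E\oplus\overline E$.

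We call $X$ \emph{stable} if $X\simeq U(X)$, where $U$ is $c_0$ or $\ell_p$ for some $1\le p<\infty$. Every elementary space is stable; for $F_i$ this follows from $U_i(F_i)\prec F_i$ and Pe{\l}czy\'nski's decomposition method. Thus every $W_D$ is isomorphic to its square. We shall often use the observation that
\begin{equation}\label{eq:absorb}
 Y\simeq Y\oplus Y\ \text{ and }\ Y\prec E\quad\implies\quad E\simeq E\oplus Y.
\end{equation}
In particular, $W_D\prec W$ for every $D$, and $W_D\simeq W$ when $D$ contains all eleven elementary spaces.

Let $\sG_Y$ be the operator ideal whose components are the \emph{closed} linear spans of the operators factoring through $Y$, and put $\sG_Y(X)=\sG_Y\cap\sB(X)$. If $Y\neq0$, this ideal contains all finite-rank operators. If $Y\simeq Y\oplus Y$, the operators factoring through $Y$ are closed under addition, so a Neumann series gives
\begin{equation}\label{eq:identity}
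 I_E\in\sG_Y\quad\implies\quad E\prec Y.
\end{equation}

On a $c_0$- or $\ell_p$-sum, $J_n$ denotes the inclusion of the $n$th summand and $P_M$ the projection onto the summands indexed by $M\subseteq\N$. The symbols $P_{>n}$ and $P_{\le n}$ have the obvious meaning. Coordinate projections of the inner sequence space are denoted by $\pi_M$.

\subsection{Background on sums of finite-dimensional spaces}
We use two standard consequences of the gliding hump argument. Let $U\in\{c_0,\ell_1,\ell_2\}$. First, $I_U$ factors through every non-compact operator on a $U$-sum of finite-dimensional spaces. Second, every infinite-dimensional closed subspace of $W_D$ contains a copy of a member of $D\cap\{c_0,\ell_1,\ell_2\}$. Recall also that $F_i\not\prec U_i$, because the projection constants of $\ell_1^n$ and $\ell_2^n$ are unbounded. The deeper results that we need are the following.

\begin{theorem}[Bourgain--Casazza--Lindenstrauss--Tzafriri {\cite[Chapter 8]{BCLT}}]\label{th:BCLT}
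For $i=1,2$, every infinite-dimensional complemented subspace of $F_i$ is isomorphic to $U_i$ or to $F_i$.
\end{theorem}

Since the field matters in this paper, Remark~\ref{rem:scalars} derives the complex case of this theorem from the real case.

\begin{theorem}[Laustsen--Loy--Read \cite{LLR}, Laustsen--Schlumprecht--Zs\'ak \cite{LSZ}]\label{th:LLR}
For $i=3,4$ and $T\in\sB(F_i)$, either $T\in\sG_{U_i}$ or $I_{F_i}$ factors through $T$.
\end{theorem}

Bourgain proved that $C(K,L_1)$, $L_1(C(K))$ and all their duals have the Dunford--Pettis property \cite{Bou81}. Hence $Z_1^{**}$ and $Z_2^*$ have it. The space $F_3^{**}=F_4^*=(\bigoplus_n\ell_2^n)_{\ell_\infty}$ does not, as it contains a complemented copy of $\ell_2$. Therefore
\begin{equation}\label{eq:Bourgain}
 F_3\not\prec Z_1\qquad\text{and}\qquad F_4\not\prec Z_2.
\end{equation}

\subsection{Background on Banach algebras and \texorpdfstring{$K$}{K}-theory}
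Let $\sQ$ be a unital real or complex Banach algebra. Its Jacobson radical $\rad\sQ$ consists of those $x$ for which $1-xb$ is invertible for all $b\in\sQ$. It is a closed ideal of quasinilpotent elements, $\rad M_k(\sQ)=M_k(\rad\sQ)$, and $\rad(e\sQ e)=e\sQ e\cap\rad\sQ$ for every idempotent $e$. If $t-t^2\in\rad\sQ$, then the binomial series defines an idempotent
\begin{equation}\label{eq:lift}
 s=\tfrac12+\bigl(t-\tfrac12\bigr)\bigl(1-4(t-t^2)\bigr)^{-1/2}\qquad\text{with}\qquad s-t\in\rad\sQ.
\end{equation}

We use topological $K$-theory; see \cite{Blackadar} for complex scalars and \cite{Schroder,Wood} for real scalars. For a Banach algebra $\sA$ and $n\ge1$, the group $K_n(\sA)$ consists of the stable homotopy classes of invertible matrices $1+a$, where $a$ has entries in $C_0(\R^{n-1},\sA)$. A closed ideal $\mathscr I$ gives a natural long exact sequence
\[
 \dots\to K_n(\mathscr I)\to K_n(\sA)\to K_n(\sA/\mathscr I)\to K_{n-1}(\mathscr I)\to\dots.
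\]
Bott periodicity gives $K_0(\sA)\cong K_8(\sA)$ over either field, and
\begin{equation}\label{eq:Bott}
 K_7(\R)=K_7(\CC)=0,\qquad K_6(\R)=0,\qquad K_6(\CC)\cong\Z.
\end{equation}
If $\mathscr I$ is contained in the radical, the homotopy $1+ta$ shows that $K_n(\mathscr I)=0$ for $n\ge1$. The quotient map then induces isomorphisms on $K_n$ for $n\ge2$.

\section{Results for operators on the summands}\label{sec:operators}

\subsection{Tail estimates}
We start with a well-known block version of Pitt's theorem. In its statement, $p=\infty$ refers to the $c_0$-sum.

\begin{lemma}[Small tails]\label{lem:tails}
Let $1\le q<p\le\infty$ and let $T\colon(\bigoplus_nX_n)_{\ell_p}\to(\bigoplus_nY_n)_{\ell_q}$ be an operator. Then $\norm{P_{>n}TP_{>n}}\to0$. If all $X_n$ are finite-dimensional, then $\norm{P_{>n}T}\to0$. If all $Y_n$ are finite-dimensional, then $\norm{TP_{>n}}\to0$.
\end{lemma}

\begin{proof}
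If the first assertion fails, there are $\varepsilon>0$ and successive finite intervals $I_k$ with $\norm{P_{I_k}TP_{I_k}}>\varepsilon$. Averaging over independent signs gives
\[
 \sum_{k\le N}P_{I_k}TP_{I_k}=\mathbb E_\theta\Bigl(\sum_{k\le N}\theta_kP_{I_k}\Bigr)T\Bigl(\sum_{k\le N}\theta_kP_{I_k}\Bigr).
\]
This operator has norm at most $\norm T$, so $\varepsilon N^{1/q}\le\norm TN^{1/p}$ for all $N$, which is impossible.

If the $X_n$ are finite-dimensional, then $TP_{\le n}$ has finite rank, so $\norm{P_{>m}TP_{\le n}}\to0$ as $m\to\infty$. If the $Y_n$ are finite-dimensional, then $P_{\le n}T$ has finite rank, so $\norm{P_{\le n}TP_{>m}}\to0$ because $p>1$. Together with the first assertion, these give the other two.
\end{proof}

\subsection{Reduction to diagonal form}
Bilinear forms allow us to treat the four spaces $Z_i$ together. Let $q\in\{1,2\}$, and put $Z=c_0(\ell_q)$ and $Z'=\ell_1(\ell_{q'})$, where $\ell_{q'}$ means $c_0$ if $q=1$ and $\ell_2$ if $q=2$. These spaces norm each other under the pairing $\langle x,y\rangle=\sum_{n,j}x_{nj}y_{nj}$. We denote the unit vectors of both by $e_{nj}$.

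A bounded bilinear form $\beta$ on $Z\times Z'$ can be written as
\[
 \beta(x,y)=\sum_n\langle S_nx,y_n\rangle,\qquad S_n\colon Z\to\ell_q,\qquad\norm\beta=\sup_n\norm{S_n}.
\]
We call the $S_n$ its \emph{rows} and put $S_{n,m}=S_nJ_m$. By Lemma~\ref{lem:tails},
\begin{equation}\label{eq:rows}
 \lim_{m\to\infty}\norm{S_nP_{>m}}=0\qquad(n\in\N).
\end{equation}
The \emph{form of} an operator $T$ is $\langle Tx,y\rangle$ if $T\in\sB(Z)$, and $\langle x,Ty\rangle$ if $T\in\sB(Z')$. In both cases it has norm $\norm T$.

\begin{lemma}[Diagonal reduction]\label{lem:diagonal}
Suppose that $\beta(e_{nj},e_{nj})=1$ for all $n,j$. Then there are infinite sets $M\subseteq\N$ and $M_n\subseteq\N$, $n\in M$, such that
\[
 |\beta(x,y)-\langle x,y\rangle|\le\tfrac34\norm x\norm y
\]
whenever $x$ and $y$ are supported in $\Lambda=\{(n,j):n\in M,\ j\in M_n\}$.
\end{lemma}

\begin{proof}
For each $n$, consider the function $L\mapsto\sum_{m<n}\norm{\pi_LS_{n,m}}^q$ on the infinite subsets of $\N$. Choose $L_n$ at which it is within $1/n$ of its infimum, and put $a_{n,m}=\norm{\pi_{L_n}S_{n,m}}$. No summand increases when $L$ shrinks, so
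\[
 \norm{\pi_LS_{n,m}}^q\ge a_{n,m}^q-1/n\qquad(m<n,\ L\subseteq L_n\text{ infinite}).
\]
Take disjoint infinite subsets $L^1,\dots,L^{n-1}$ of $L_n$. For $x_1,\dots,x_{n-1}$ in the unit ball of $\ell_q$, the vector
\[
 \sum_{m<n}\pi_{L^m}S_{n,m}x_m=\mathbb E_\theta\Bigl(\sum_{m<n}\theta_m\pi_{L^m}\Bigr)S_n\Bigl(\sum_{m<n}\theta_mJ_mx_m\Bigr)
\]
has norm at most $\norm\beta$. The terms on the left are disjointly supported, and taking the supremum over the $x_m$ yields
\[
 \sum_{m<n}a_{n,m}^q\le\norm\beta^q+1.
\]

Choose an infinite set $N$ such that $a_m=\lim_{n\in N}a_{n,m}$ exists for every $m$. Then $\sum_ma_m^q<\infty$, so $a_m\to0$. Using this and \eqref{eq:rows}, recursively choose $n_1<n_2<\dots$ in $N$ such that
\[
 a_{n_k}<2^{-k-2},\qquad a_{n_l,n_k}<2^{-k-2}\quad(l>k),\qquad\norm{S_{n_k}P_{\ge n_{k+1}}}<\tfrac14.
\]
Let $M=\{n_k:k\in\N\}$.

The matrix of $S_{n,n}-I$ has zero diagonal, so there is an infinite $M_n\subseteq L_n$ with $\norm{\pi_{M_n}(S_{n,n}-I)\pi_{M_n}}\le1/4$. For $q=1$ this is Rosenthal's disjointification lemma \cite{Ros}, applied to the columns. For $q=2$ all rows and columns tend to zero, and $M_n$ can be chosen so that the absolute values of the retained entries have sum at most $1/4$.

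Let $x$ be supported in $\Lambda$ and let $n\in M$. The blocks of $x$ before $n$, at $n$ and after $n$ each contribute at most $\norm x/4$ to $\norm{\pi_{M_n}S_nx-x_n}$. Pairing with $y_n$ and summing over $n$ proves the lemma.
\end{proof}

\begin{remark}\label{rem:scalars}
A simpler selection works for a form with unit diagonal on $F_1\times F_2$. Fix $m$ and $k$, and let $L$ be a uniformly random $k$-element subset of $\{1,\dots,n\}$. Bounding norms by sums of absolute values of entries gives
\[
 \mathbb E\norm{\pi_LS_nP_{\le m}}\le\frac{km^2\norm\beta}{n},\qquad
 \mathbb E\norm{\pi_L(S_{n,n}-I)\pi_L}\le\frac{k^2\norm\beta}{n-1}.
\]
Together with \eqref{eq:rows}, this gives the conclusion of the lemma for a rapidly increasing sequence $(n_k)$ and sets $M_{n_k}$ of size $k$.

Now let $i\in\{1,2\}$ and $T\in\sB(F_i)$. One of $T$ and $I-T$ has diagonal entries of modulus at least $1/2$ on at least half the coordinates of infinitely many blocks. After restricting to such coordinates and rescaling, the selection above shows that $I_{F_i}$ factors through that operator. By the decomposition method, $F_i$ is primary over either field. If $H$ is an infinite-dimensional complemented subspace of the complex space $F_i$, then the real case of Theorem~\ref{th:BCLT} shows that $H\oplus\overline H$ is isomorphic to $U_i$ or $F_i$. Both are primary and isomorphic to their conjugates, so the complex case follows.
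\end{remark}

\subsection{Dichotomy for operators on \texorpdfstring{$Z_i$}{Zi}}

\begin{proposition}[Factorisation dichotomy]\label{prop:dichotomy}
Let $1\le i\le4$ and $T\in\sB(Z_i)$. Then either $T\in\sG_{F_i\oplus V_i}$ or $I_{Z_i}$ factors through $T$.
\end{proposition}

\begin{proof}
Let $\beta$ be the form of $T$, with rows $S_n$. For $S\colon Z\to\ell_q$ put $d(S)=\inf_r\norm{\pi_{>r}S}$. This quantity is continuous in $S$ and unchanged by finite-rank perturbations. Set
\[
 \delta=\inf_N\sup_{n>N}d(S_nP_{>N}).
\]

Suppose that $\delta=0$, and let $\varepsilon>0$. There are $N$ and strictly increasing integers $r_n$ such that $\norm{\pi_{>r_n}S_nP_{>N}}\le\varepsilon$ for $n>N$. Let $P'$ be the projection onto the coordinates $(n,j)$ with $n>N$ and $j>r_n$. Then $\norm{P'TP_{>N}}\le\varepsilon$ if $Z_i=Z$, and $\norm{P_{>N}TP'}\le\varepsilon$ if $Z_i=Z'$. Both $I-P'$ and $I-P_{>N}$ factor through $F_i\oplus V_i$. Hence $T\in\sG_{F_i\oplus V_i}$.

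Suppose that $\delta>0$. By \eqref{eq:rows}, there are $n_1<n_2<\dots$ and successive finite intervals $I_k$ such that $d(S_{n_k}P_{I_k})>\delta/2$. This inequality survives the removal of finitely many coordinates from the domain and the range. For each $k$, we can therefore choose two disjointly supported sequences $(x_{kj})_j$ and $(y_{kj})_j$ of finitely supported vectors in the unit balls of $Z$ and $Z'$, supported in $I_k\times\N$ and $\{n_k\}\times\N$ respectively, with
\[
 \beta(x_{kj},y_{kj})=\delta/2.
\]
By disjointness, $Ae_{kj}=x_{kj}$ and $Be_{kj}=y_{kj}$ define contractions $A\in\sB(Z)$ and $B\in\sB(Z')$. The transposed matrices send unit vectors to multiples of unit vectors. Since $Z$ and $Z'$ norm each other, they define contractions $A^t\in\sB(Z')$ and $B^t\in\sB(Z)$.

Let $T'=(2/\delta)B^tTA$ if $Z_i=Z$, and $T'=(2/\delta)A^tTB$ if $Z_i=Z'$. The form of $T'$ is $(2/\delta)\beta(Ax,By)$, to which Lemma~\ref{lem:diagonal} applies. The compression of $T'$ to the coordinates in $\Lambda$ is within $3/4$ of the identity, and so is invertible. These coordinates span a copy of $Z_i$, so $I_{Z_i}$ factors through $T$.
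\end{proof}

\subsection{Operators between different summands}
Put $F_i^\circ=U_i$ and $Z_i^\circ=U_i\oplus V_i$. For $X\in\{F_i,Z_i\}$, the projections $P_{\le n}$ on $X$ factor through $X^\circ$. We write
\[
 \sQ(X)=\sB(X)/\sG_{X^\circ}(X).
\]

\begin{lemma}\label{lem:cross}
Let $X_i\in\{F_i,Z_i\}$ and $X_j\in\{F_j,Z_j\}$, where $i\ne j$, and let $N\in\sB(X_i)$.
\begin{enumerate}[label=(\alph*)]
\item If $N$ factors through one of $c_0,\ell_1,\ell_2$ other than $U_i$, then $\norm{P_{>n}NP_{>n}}\to0$. Consequently, $\sG_{c_0\oplus\ell_1\oplus\ell_2}(X_i)=\sG_{X_i^\circ}(X_i)$.
\item If $N$ factors through $X_j$, then a power of $N$ belongs to $\sG_{X_i^\circ\oplus X_j^\circ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:tails} to the factor defined on $X_i$ if $U_i=c_0$, and to the factor with values in $X_i$ if $U_i=\ell_1$. The last assertion follows because $N-P_{>n}NP_{>n}\in\sG_{X_i^\circ}$.

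For (b), write $N=TS$ with $S\colon X_i\to X_j$ and $T\colon X_j\to X_i$. The identity $(ST)^{k+1}=S(TS)^kT$ allows us to interchange $i$ and $j$. If $U_i\ne U_j$, we may thus assume that $U_i=c_0$ and $U_j=\ell_1$. Lemma~\ref{lem:tails} then gives $S\in\sG_{X_i^\circ\oplus X_j^\circ}$.

If $U_i=U_j$, we may assume that $(i,j)$ is $(3,1)$ or $(4,2)$. By \eqref{eq:Bourgain}, $I_{F_i}$ does not factor through $N$. If $X_i=F_i$, Theorem~\ref{th:LLR} gives $N\in\sG_{U_i}$. If $X_i=Z_i$, Proposition~\ref{prop:dichotomy} gives $N=\lim_k(A_kB_k+C_k)$, where $B_k\colon Z_i\to F_i$, $A_k\colon F_i\to Z_i$ and $C_k\in\sG_{V_i}$. By Theorem~\ref{th:LLR}, $B_kNA_k\in\sG_{U_i}$. Therefore
\[
 N^3=\lim_k(A_kB_k+C_k)N(A_kB_k+C_k)\in\sG_{U_i\oplus V_i}.\qedhere
\]
\end{proof}

\begin{definition}
Spaces $X_1,\dots,X_r$ are \emph{separated modulo} $Y$ if, for $i\ne j$, every operator on $X_i$ which factors through $X_j$ has a power in $\sG_Y$.
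\end{definition}

Let $X=Y\oplus X_1\oplus\dots\oplus X_r$ and $\sQ=\sB(X)/\sG_Y(X)$. The projections onto the $X_i$ give orthogonal idempotents $e_i\in\sQ$ with sum $1$, and $e_i\sQ e_i$ is naturally identified with $\sB(X_i)/\sG_Y(X_i)$.

\begin{lemma}[Off-diagonal entries]\label{lem:radical}
If $X_1,\dots,X_r$ are separated modulo $Y$, then $e_i\sQ e_j\subseteq\rad\sQ$ for $i\ne j$.
\end{lemma}

\begin{proof}
Let $x\in e_i\sQ e_j$ and $b\in\sQ$. By hypothesis $xbe_i$ is nilpotent. Since $(xb)^{k+1}=(xbe_i)^kxb$, so is $xb$. Hence $1-xb$ is invertible.
\end{proof}

Let $R_i=\bigoplus_{j\ne i}Z_j$. Every finite sum of elementary spaces other than $F_i$ and $Z_i$ is isomorphic to a complemented subspace of $R_i$.

\begin{corollary}\label{cor:radical}
If an operator on $X\in\{F_i,Z_i\}$ factors through $R_i$, then its class belongs to $\rad\sQ(X)$.
\end{corollary}

\begin{proof}
Take $Y=c_0\oplus\ell_1\oplus\ell_2$, $X_i=X$ and $X_j=Z_j$ for $j\ne i$. By Lemma~\ref{lem:cross}, these spaces are separated modulo $Y$, and $e_i\sQ e_i=\sQ(X)$. The class in question lies in $\sum_{j\ne i}e_i\sQ e_j\sQ e_i$, which is contained in $e_i\sQ e_i\cap\rad\sQ$ by Lemma~\ref{lem:radical}.
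\end{proof}

\section{Classification up to mutual complementation}\label{sec:support}

We first transfer Theorem~\ref{th:BCLT} to the quotient algebra, using a version of Freyd's method for splitting idempotents \cite{Freyd}.

\begin{lemma}[Idempotents in the quotient]\label{lem:idempotent}
Let $i\in\{1,2\}$ and let $s$ be a non-zero idempotent in $\sQ(F_i)$. Then $asb=1$ for some $a,b\in\sQ(F_i)$.
\end{lemma}

\begin{proof}
Write $F=F_i$ and $U=U_i$, and let $\equiv$ denote congruence modulo $\sG_U$. Let $S\in\sB(F)$ represent $s$, and put $\widehat S=\diag(S,S,\dots)$ on $U(F)$. Since $U(U)\simeq U$, we have $\widehat S^2\equiv\widehat S$. Let $\sigma$ and $\tau$ be the right and left shifts on $U(F)$, and set
\[
 \Phi=I-\widehat S+\sigma\widehat S,\qquad\Psi=I-\widehat S+\tau\widehat S.
\]
The shifts commute with $\widehat S$, so $\Psi\Phi\equiv I$ and $I-\Phi\Psi\equiv(I-\sigma\tau)\widehat S$.

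Choose $B\colon U(F)\to U$ and $A\colon U\to U(F)$ such that $C=\Psi\Phi+AB$ satisfies $\norm{I-C}<1$. Then $C$ is invertible and $C^{-1}\equiv I$. The operator
\[
 \Pi=I-\begin{pmatrix}\Phi\\ B\end{pmatrix}C^{-1}\begin{pmatrix}\Psi&A\end{pmatrix}
\]
is a projection on $U(F)\oplus U\simeq F$. If $u$ and $v$ are the inclusion of, and the projection onto, the first copy of $F$ in this space, then $\Pi\equiv uSv$. Hence
\[
 S\equiv v\Pi u\qquad\text{and}\qquad\Pi\equiv\Pi uSv\Pi.
\]
Let $H$ be the range of $\Pi$. As $s\ne0$, the first congruence shows that $H\not\prec U$. Thus $H\simeq F$ by Theorem~\ref{th:BCLT}, and the second congruence gives the result.
\end{proof}

\begin{proposition}[Existence of the hereditary set]\label{prop:existence}
If $E\prec W$ is infinite-dimensional, then $E\sim W_D$ for some hereditary set $D$.
\end{proposition}

\begin{proof}
Choose a minimal hereditary set $D$ with $E\prec W_D$. Order $D$ by the relations $U_i<F_i<Z_i$ and $V_i<Z_i$. By \eqref{eq:absorb}, it is enough to show that $X\prec E$ for every maximal member $X$ of $D$. If $D=\{X\}$, then $X$ is $c_0$, $\ell_1$ or $\ell_2$, and $E\simeq X$. Otherwise $D\setminus\{X\}$ is hereditary; put $R=W_{D\setminus\{X\}}$.

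Since $E\prec X\oplus R$, there are $J\colon E\to X$ and $Q\colon X\to E$ such that $I_E-QJ$ factors through $R$. By minimality and \eqref{eq:identity}, $I_E\notin\sG_R$. Put $T=JQ\in\sB(X)$. Modulo $\sG_R$ we have $QTJ=(QJ)^2\equiv I_E$, so
\begin{equation}\label{eq:notin}
 T\notin\sG_R.
\end{equation}
In particular, $T$ is not compact, because $X$ has a basis.

If $X$ is $c_0$, $\ell_1$ or $\ell_2$, it follows that $I_X$ factors through $T$. The same follows from \eqref{eq:notin} and Theorem~\ref{th:LLR} if $X$ is $F_3$ or $F_4$, and from \eqref{eq:notin} and Proposition~\ref{prop:dichotomy} if $X=Z_i$. Since $T$ factors through $E$, we obtain $X\prec E$ in all these cases.

Finally, let $X=F_i$ with $i\in\{1,2\}$, so that $U_i\prec R\prec R_i$. Let $t$ be the class of $T$ in $\sQ(F_i)$. The operator $T-T^2=J(I_E-QJ)Q$ factors through $R$. By Corollary~\ref{cor:radical} and \eqref{eq:lift}, there is an idempotent $s$ with $s-t\in\rad\sQ(F_i)$. If $s=0$, then $I-T$ is invertible modulo $\sG_{U_i}$, hence modulo $\sG_R$. As $T(I-T)\in\sG_R$, this contradicts \eqref{eq:notin}.

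Lemma~\ref{lem:idempotent} therefore gives $a,b$ with $asb=1$, and then $atb$ is invertible. Thus $I_{F_i}-ATB\in\sG_{U_i}$ for some operators $A,B$. Approximating this difference by an operator factoring through $U_i$, we find that $F_i\prec E\oplus U_i$. Since $T$ is not compact, $I_{U_i}$ factors through $T$. Hence $U_i\prec E$, and $E\oplus U_i\simeq E$ by \eqref{eq:absorb}.
\end{proof}

\begin{proposition}[Uniqueness of the hereditary set]\label{prop:uniqueness}
Let $D$ be hereditary and let $X$ be elementary. Then $X\prec W_D$ if and only if $X\in D$.
\end{proposition}

\begin{proof}
Suppose that $X\prec W_D$ and $X\notin D$. Then $X$ is not one of $c_0,\ell_1,\ell_2$, since these spaces are totally incomparable and $X$ contains one of those which belong to $D$.

If $X=F_i$, then $W_D\prec R_i$. By Corollary~\ref{cor:radical}, the identity of $\sQ(F_i)$ belongs to the radical, so $\sQ(F_i)=0$. By \eqref{eq:identity}, this gives $F_i\prec U_i$, which is false.

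If $X=Z_i$, then $W_D\prec F_i\oplus R_i$. By Corollary~\ref{cor:radical}, some operator factoring through $F_i$ has invertible class in $\sQ(Z_i)$. Hence $I_{Z_i}\in\sG_{F_i\oplus V_i}$, and \eqref{eq:identity} gives $I_{Z_i}=S+N$, where $S$ factors through $F_i$ and $N$ through $V_i$. By Lemma~\ref{lem:cross}(a), $P_{>n}SP_{>n}$ is invertible on $P_{>n}Z_i$ for large $n$. Thus $V_i$ embeds in $F_i$. This is impossible, because every infinite-dimensional closed subspace of $F_i$ contains a copy of $U_i$.
\end{proof}

\section{Computation of the \texorpdfstring{$K$}{K}-groups}\label{sec:K}

For a Banach space $X$, write $k_n(X)=K_n(\sB(X))$. The link with our problem is the following Banach space form of an observation of Cuntz \cite{Cuntz}.

\begin{lemma}\label{lem:Cuntz}
If $X\simeq X\oplus X$, then the isomorphism classes of spaces $E\sim X$ form a group under direct sum, with neutral element $X$. This group is isomorphic to $k_0(X)$.
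\end{lemma}

\begin{proof}
Idempotent matrices over $\sB(X)$ are equivalent exactly when their ranges are isomorphic. Thus $k_0(X)$ is the Grothendieck group of the isomorphism classes of spaces $E\prec X$, and $[X]=0$. Every element has the form
\[
 [E_1]-[E_2]=[E_1\oplus E_3\oplus X],\qquad\text{where }E_2\oplus E_3\simeq X,
\]
so it is represented by a space $E\sim X$. If $E,E'\sim X$ and $[E]=[E']$, then $E\oplus H\simeq E'\oplus H$ for some $H\prec X$. Adding a complement of $H$ and using \eqref{eq:absorb} gives $E\simeq E'$.
\end{proof}

\subsection{An exact sequence for direct sums}
We need Morita invariance in a simple case. It is well known, and we give a proof which covers both fields.

\begin{lemma}[Full corners]\label{lem:Morita}
Let $X$ and $Y$ be Banach spaces.
\begin{enumerate}[label=(\alph*)]
\item Let $Y'\prec Y$, and let $u\colon Y'\to X$ and $v\colon X\to Y'$ satisfy $vu=I$. For $n\ge1$, the map $k_n(Y')\to K_n(\sG_Y(X))$ induced by $T\mapsto uTv$ does not depend on $u$ and $v$.
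\item If $Y'=Y$, this map is an isomorphism.
\item If $X$ is stable, then $k_n(X)=0$ for all $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sA=\sG_Y(X)$ and $\Omega=\R^{n-1}$. Let $x$ be a rectangular matrix over $C_0(\Omega,\sA)$, and let $y$ be a constant matrix over $\sA$ of the transposed size. Then
\begin{equation}\label{eq:swap}
 \begin{pmatrix}1&0\\y&1\end{pmatrix}
 \begin{pmatrix}1+xy&x\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\-y&1\end{pmatrix}
 =\begin{pmatrix}1&x\\0&1+yx\end{pmatrix}.
\end{equation}
Thus $1+xy$ is invertible exactly when $1+yx$ is. Scaling $y$ to zero in the two outer factors, and the off-diagonal entries to zero in the triangular matrices, shows that they then have the same class in $K_n(\sA)$. If $(u',v')$ is a second pair and $1+b$ represents an element of $k_n(Y')$, the choice $x=ubv'$, $y=u'v$ proves (a).

For (b), put $e=uv$. Then $\sB(Y)\cong e\sA e$, and $\sA e\sA$ has dense linear span in $\sA$. For any locally compact space $\Omega'$, a partition of unity shows that every square matrix over $C_0(\Omega',\sA)$ can be approximated by products $xy$, where $x$ has entries in $C_0(\Omega',\sA e)$ and $y$ has entries in $e\sA$. Since $yx$ has entries in $C_0(\Omega',e\sA e)$, surjectivity follows from \eqref{eq:swap}.

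For injectivity, let $b$ have entries in $C_0(\Omega,e\sA e)$, and let $1+a_t$ be a path of invertible matrices over $C_0(\Omega,\sA)$ with $a_0=b$ and $a_1=0$. Apply the approximation on $\Omega'=(0,1)\times\Omega$ to $a_t-(1-t)b$. We obtain $x_t$ and $y$ with $x_0=x_1=0$ such that $1+(1-t)b+x_ty$ is invertible for all $t$. By \eqref{eq:swap},
\[
 1+\begin{pmatrix}e1\\y\end{pmatrix}\begin{pmatrix}(1-t)b&x_t\end{pmatrix}
\]
is a path of invertible matrices over $C_0(\Omega,e\sA e)$. It joins $\left(\begin{smallmatrix}1+b&0\\yb&1\end{smallmatrix}\right)$ to the identity, so $[1+b]=0$ in $K_n(e\sA e)$.

Part (c) is the Eilenberg swindle. Suppose that $X\simeq U(X)$. Let $\varphi,\iota\colon k_n(X)\to k_n(U(X))$ be induced by $T\mapsto\diag(T,T,\dots)$ and $T\mapsto\diag(T,0,0,\dots)$. By (a), applied to the shifts, $T\mapsto\diag(0,T,T,\dots)$ also induces $\varphi$. Hence $\varphi=\iota+\varphi$, and $\iota=0$. By (b), $\iota$ is an isomorphism.
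\end{proof}

In particular, $Y'\prec Y$ gives a \emph{canonical map} $k_n(Y')\to k_n(Y)$.

\begin{proposition}[Mayer--Vietoris sequence]\label{prop:MV}
Let $X=Y\oplus X_1\oplus\dots\oplus X_r$, where the $X_i$ are stable and separated modulo $Y$. Suppose that there are spaces $Y_i$ with $Y_i\prec Y$, $Y_i\prec X_i$ and $\sG_Y(X_i)=\sG_{Y_i}(X_i)$. Then, for $n\ge2$, there is an exact sequence
\[
 \bigoplus_ik_n(Y_i)\to k_n(Y)\to k_n(X)\to\bigoplus_ik_{n-1}(Y_i)\to k_{n-1}(Y),
\]
whose first and last arrows are the sums of the canonical maps. It is natural with respect to inclusions of subfamilies of $X_1,\dots,X_r$.
\end{proposition}

\begin{proof}
Put $\sQ=\sB(X)/\sG_Y(X)$ and $\sQ_i=e_i\sQ e_i=\sB(X_i)/\sG_{Y_i}(X_i)$. By Lemma~\ref{lem:radical}, the homomorphism $\bigoplus_i\sQ_i\to\sQ/\rad\sQ$ is surjective, and its kernel is $\bigoplus_i\rad\sQ_i$. Hence the inclusion of $\bigoplus_i\sQ_i$ in $\sQ$ induces an isomorphism on $K_n$.

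By Lemma~\ref{lem:Morita}(c), the connecting map $K_n(\sQ_i)\to K_{n-1}(\sG_{Y_i}(X_i))$ is an isomorphism. Lemma~\ref{lem:Morita}(b) now gives
\[
 K_n(\sQ)\cong\bigoplus_ik_{n-1}(Y_i),\qquad K_{n-1}(\sG_Y(X))\cong k_{n-1}(Y).
\]
Substitute these, in degrees $n$ and $n+1$, into the long exact sequence of the ideal $\sG_Y(X)$. By naturality, its connecting map is induced on the $i$th summand by $\sB(Y_i)\to\sG_{Y_i}(X_i)\to\sG_Y(X)$. By Lemma~\ref{lem:Morita}(a), this induces the same map as $\sB(Y_i)\to\sB(Y)\to\sG_Y(X)$, which identifies it with the canonical map. All the homomorphisms used commute with inclusions of subfamilies.
\end{proof}

\subsection{The cycle group}
We apply the exact sequence twice, first to the vertices of $\Gamma_D$ and then to its edges.

\begin{proposition}\label{prop:K0}
Let $D$ be hereditary. Then $k_0(W_D)=0$ if $\K=\R$, and $k_0(W_D)\cong H_1(\Gamma_D)$ if $\K=\CC$.
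\end{proposition}

\begin{proof}
For a non-empty set $S\subseteq\{c_0,\ell_1,\ell_2\}$, we have $W_S\simeq\K\oplus W_S$, and the members of $S$ are separated modulo $\K$ by Lemma~\ref{lem:tails}. Apply Proposition~\ref{prop:MV} with $Y=Y_i=\K$. The first and last arrows are the surjective summation maps, so
\begin{equation}\label{eq:vertices}
 k_n(W_S)\cong\Bigl\{g\in K_{n-1}(\K)^S:\sum_{v\in S}g_v=0\Bigr\}\qquad(n\ge2).
\end{equation}
By naturality, the canonical map associated with $S'\subseteq S$ is extension by zero.

Now let $S$ be the vertex set of $\Gamma_D$ and put $Y=W_S$. For each $i$ with $F_i\in D$, let $X_i=Z_i$ if $Z_i\in D$, and let $X_i=F_i$ otherwise. Then $W_D\simeq Y\oplus\bigoplus_iX_i$. By Lemma~\ref{lem:cross}, Proposition~\ref{prop:MV} applies with $Y_i=X_i^\circ$. Since $k_8(Y)=0$ by \eqref{eq:vertices} and \eqref{eq:Bott}, we obtain
\[
 k_0(W_D)\cong k_8(W_D)\cong\ker\Bigl(\bigoplus_ik_7(X_i^\circ)\to k_7(Y)\Bigr).
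\]

Put $G=K_6(\K)$. By \eqref{eq:vertices}, we have $k_7(F_i^\circ)=0$ and $k_7(Z_i^\circ)\cong G$. The canonical map from the latter group to $k_7(Y)\subseteq G^S$ sends $g$ to the function which equals $g$ at $V_i$, $-g$ at $U_i$, and zero elsewhere. The map in the last display is therefore the boundary map of the graph $\Gamma_D$ with coefficients in $G$. By \eqref{eq:Bott}, $G=0$ for real scalars and $G\cong\Z$ for complex scalars.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{th:real}]
Let $E\prec W$ be infinite-dimensional. Propositions~\ref{prop:existence} and~\ref{prop:uniqueness} give a unique hereditary set $D$ with $E\sim W_D$. By Proposition~\ref{prop:K0} and Lemma~\ref{lem:Cuntz}, $E\simeq W_D$. Conversely, every $W_D$ satisfies $W_D\prec W$ and has an unconditional basis.

To count the hereditary sets, fix the non-empty vertex set $S$. For each $i$, there is one possibility for $D\cap\{F_i,Z_i\}$ if $U_i\notin S$, there are two if $U_i\in S$ and $V_i\notin S$, and there are three if $U_i,V_i\in S$. The sets $\{c_0\}$, $\{\ell_1\}$, $\{\ell_2\}$, $\{c_0,\ell_1\}$, $\{c_0,\ell_2\}$, $\{\ell_1,\ell_2\}$ and $\{c_0,\ell_1,\ell_2\}$ thus contribute
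\[
 4+4+1+36+6+6+81=138.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complex}]
By Proposition~\ref{prop:K0} and Lemma~\ref{lem:Cuntz}, the isomorphism classes of spaces $E\sim W_D$ form a group isomorphic to $H_1(\Gamma_D)$, with neutral element $W_D$. Let $W_{D,z}$ be a complemented subspace of $W$ in the class corresponding to $z$. Propositions~\ref{prop:existence} and~\ref{prop:uniqueness} give every assertion except the one about conjugates.

Let $E=W_{D,z}$, and write $W_D^\R$ for the real version of $W_D$. The real space underlying $W_D$ is isomorphic to $W_D^\R\oplus W_D^\R\simeq W_D^\R$. Hence $E_\R\sim W_D^\R$, and the real case gives
\begin{equation}\label{eq:realification}
 (W_{D,z})_\R\simeq W_D^\R.
\end{equation}
Complexifying, we get $E\oplus\overline E\simeq W_D$. Since $\overline E\sim W_D$, its class is the inverse of the class of $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
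The space $W_D$ has all four properties in (a). A complex Banach lattice, or a space with an unconditional basis, is isomorphic to its conjugate. Either of the first two properties therefore gives $z=-z$, and so $z=0$ because $H_1(\Gamma_D)$ is torsion-free. The third gives $z=2z$. For the fourth, Proposition~\ref{prop:uniqueness} shows that the graph associated with an infinite-dimensional $E_i\prec Z_i$ has at most one edge. It has no non-zero cycles, so $E_i$ has an unconditional basis by Theorem~\ref{th:complex}. The same is then true of $E$.

One direction of (b) is \eqref{eq:realification}. Conversely, if $E_\R\simeq W_D^\R$, then $E\oplus\overline E\simeq W_D$, so $E\prec W$. Thus $E\simeq W_{D',z}$ for some $D'$ and $z$. By \eqref{eq:realification} and Theorem~\ref{th:real}, $D'=D$.
\end{proof}

\begin{remark}
The integer invariant also occurs in superreflexive spaces. Let $1<q<p<\infty$ and $X=\ell_p(\ell_q)\oplus\ell_q(\ell_p)$. By Lemma~\ref{lem:tails}, Proposition~\ref{prop:MV} applies with $Y=Y_1=Y_2=\ell_p\oplus\ell_q$. Together with the argument for \eqref{eq:vertices}, it gives $k_0(X)\cong k_7(Y)\cong K_6(\K)$. Hence every real space $E\sim X$ is isomorphic to $X$, while the complex spaces $E\sim X$ are classified by an integer. We do not classify the remaining complemented subspaces of this space.
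\end{remark}

\begin{thebibliography}{99}

\bibitem{Acu1} A.~Acuaviva, \emph{Primariness of the spaces $\ell_p(C(K))$ for $1\le p\le\infty$}, arXiv:2605.29854.

\bibitem{Acu2} A.~Acuaviva, \emph{Preservation of primariness under $\ell_1$-, $c_0$-, and $\ell_\infty$-sums of Banach spaces}, arXiv:2606.26417.

\bibitem{AA} F.~Albiac and J.~L.~Ansorena, \emph{On the permutative equivalence of squares of unconditional bases}, Adv. Math. \textbf{410} (2022); arXiv:2002.09010.

\bibitem{Blackadar} B.~Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem{Bou81} J.~Bourgain, \emph{On the Dunford--Pettis property}, Proc. Amer. Math. Soc. \textbf{81} (1981), 265--272.

\bibitem{Bou86} J.~Bourgain, \emph{Real isomorphic complex Banach spaces need not be complex isomorphic}, Proc. Amer. Math. Soc. \textbf{96} (1986), 221--226.

\bibitem{BCLT} J.~Bourgain, P.~G.~Casazza, J.~Lindenstrauss and L.~Tzafriri, \emph{Banach spaces with a unique unconditional basis, up to permutation}, Mem. Amer. Math. Soc. \textbf{54} (1985), no.~322.

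\bibitem{Cuellar} W.~Cuellar Carrera, \emph{A Banach space with a countable infinite number of complex structures}, J. Funct. Anal. \textbf{267} (2014), 1462--1487.

\bibitem{Cuntz} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. \textbf{113} (1981), 181--197.

\bibitem{Douady} A.~Douady, \emph{Un espace de Banach dont le groupe lin\'eaire n'est pas connexe}, Indag. Math. \textbf{27} (1965), 787--789.

\bibitem{EW} I.~S.~Edelstein and P.~Wojtaszczyk, \emph{On projections and unconditional bases in direct sums of Banach spaces}, Studia Math. \textbf{56} (1976), 263--276.

\bibitem{Freyd} P.~Freyd, \emph{Splitting homotopy idempotents}, Proceedings of the Conference on Categorical Algebra (La Jolla, 1965), Springer, 1966, 173--176.

\bibitem{Gowers} W.~T.~Gowers, \emph{A solution to the Schroeder--Bernstein problem for Banach spaces}, Bull. London Math. Soc. \textbf{28} (1996), 297--304.

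\bibitem{GM} W.~T.~Gowers and B.~Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. \textbf{307} (1997), 543--568.

\bibitem{HMST} D.~de Hevia, G.~Mart\'inez-Cervantes, A.~Salguero-Alarc\'on and P.~Tradacete, \emph{A negative solution to the complemented subspace problem for Banach lattices}, arXiv:2310.02196.

\bibitem{HRY} N.~Higson, J.~Roe and G.~Yu, \emph{A coarse Mayer--Vietoris principle}, Math. Proc. Cambridge Philos. Soc. \textbf{114} (1993), 85--97.

\bibitem{Lau} N.~J.~Laustsen, \emph{$K$-theory for algebras of operators on Banach spaces}, J. London Math. Soc. \textbf{59} (1999), 715--728.

\bibitem{LLR} N.~J.~Laustsen, R.~J.~Loy and C.~J.~Read, \emph{The lattice of closed ideals in the Banach algebra of operators on certain Banach spaces}, J. Funct. Anal. \textbf{214} (2004), 106--131.

\bibitem{LSZ} N.~J.~Laustsen, Th.~Schlumprecht and A.~Zs\'ak, \emph{The lattice of closed ideals in the Banach algebra of operators on a certain dual Banach space}, J. Operator Theory \textbf{56} (2006), 391--402.

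\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces I}, Springer, 1977.

\bibitem{Odell} E.~Odell, \emph{On complemented subspaces of $(\sum\ell_2)_{\ell_p}$}, Israel J. Math. \textbf{23} (1976), 353--367.

\bibitem{Pel} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. \textbf{19} (1960), 209--228.

\bibitem{Ros} H.~P.~Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. \textbf{37} (1970), 13--36.

\bibitem{Schroder} H.~Schr\"oder, \emph{$K$-theory for real $C^*$-algebras and applications}, Pitman Research Notes in Mathematics 290, Longman, 1993.

\bibitem{Wood} R.~Wood, \emph{Banach algebras and Bott periodicity}, Topology \textbf{4} (1966), 371--389.

\end{thebibliography}
\end{document}
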